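\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Absence of Singular Continuous Spectrum for the Anderson Model on Nonamenable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Anderson model on any Cayley graph of a nonamenable group
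has almost surely no singular continuous spectrum. This holds at all energies
and for every absolutely continuous single-site distribution, whatever the
strength of the disorder. The proof uses a spectral gap to show that a cocycle
formed from generalized eigenfunctions is a coboundary. On hyperbolic graphs
with weak Cauchy disorder, an analytic continuation of the Martin kernel then
locates a transition between the two remaining spectral types.
\end{abstract}

\section{Introduction}

Let $X$ be an infinite connected vertex-transitive graph of finite degree $d$,
with a base point $o$, and let $A$ be its adjacency operator on $\ell^2(X)$.
Let $(V_x)_{x\in X}$ be i.i.d.\ real random variables whose law has a density
$p$. The \emph{Anderson model} on $X$ is the self-adjoint operator $H=A+V$.
Its spectral measures may have three components:
\begin{itemize}
\item A pure point part, which describes localized states.
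\item An absolutely continuous part, which describes conducting states.
\item A singular continuous part, whose states are of neither kind.
\end{itemize}
The usual picture of the Anderson transition involves only the first two, and
it is a basic problem to decide whether the third one occurs. The standard way
to exclude it in a range of energies is to prove that one of the other two
prevails there. This gives nothing where the phase is unknown, and nothing at
the transition itself.

We solve this problem on nonamenable graphs. Recall that $X$ is
\emph{nonamenable} if $\rho=\|A\|$ is strictly less than $d$. It is
\emph{unimodular} if it satisfies the mass transport principle
\begin{equation}\label{eq:MTP}
  \sum_{y}F(o,y)=\sum_y F(y,o)
\end{equation}
for every automorphism-invariant $F:X\times X\to[0,\infty]$,
see~\cite[Chapter 8]{LP}. Both properties hold for all Cayley graphs of
finitely generated nonamenable groups, and for all regular tilings of the
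hyperbolic plane.

\begin{thm}\label{thm:main}
Let $X$ be nonamenable and unimodular, and let $p$ be any probability density.
Almost surely, $H$ has no singular continuous spectrum. Moreover, there is a
deterministic Borel set $\cL\subseteq\R$ such that, almost surely, $H$ is pure
point on $\cL$ and purely absolutely continuous on $\R\setminus\cL$.
\end{thm}

The closest earlier results are the following; see~\cite{AWbook} for
background.
\begin{itemize}
\item For bounded densities, the spectrum is pure point at large disorder and
  at extreme energies, on any graph of bounded degree~\cite{AM,Ai}.
\item On regular trees, Klein~\cite{Kl} obtained intervals of purely
  absolutely continuous spectrum at weak disorder. Aizenman and
  Warzel~\cite{AW1} gave criteria for the two phases which are complementary
  except on a critical set of energies. For trees of large degree and suitable
  potentials, Aggarwal and Lopatto~\cite{AL} proved that the phases are
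  separated by mobility edges. These works rely on the recursion satisfied by
  the Green function of a tree.
\item On general graphs, Jak\v{s}i\'c and Last~\cite{JL1,JL2} proved that the
  essential support of the absolutely continuous spectrum is deterministic and
  that the singular spectrum is simple. The resonance criterion of~\cite{AW2}
  excludes eigenvalues, but leaves open the type of the continuous spectrum.
\item On the hyperbolic square lattice, Becker and Oltman~\cite{BO} obtain
  purely absolutely continuous spectrum on a set of positive measure, at weak
  disorder.
\item For uniformly distributed potentials, recent preprints obtain pure point
  spectrum on $\Z^2$ at every disorder~\cite{O2}, and an interval of purely
  absolutely continuous spectrum in higher dimensions at weak
  disorder~\cite{O1}.
\end{itemize}

Our strategy has parallels in Gou\"ezel's work~\cite{Go} on random walks in
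hyperbolic groups. In that paper an explicit contraction estimate is
unavailable. It is replaced by a soft spectral gap for the Markov operator of
the walk, which also solves the cohomological equation for cocycles on the
boundary. Furthermore, the normalized Green kernels are treated all at once, as
a single equivariant object. We argue similarly with the kernels
$\psi_x=G(\cdot,x)/G(x,x)$ of $H$, with the space of potentials in the role of
the boundary. By the theory of Simon and Wolff~\cite{SW}, we have to show that
$\psi_o\in\ell^2$ at the energies $E$ that carry singular spectrum. This takes
two steps.

The first step is to control the norms $\|\psi_x\|$ at $E+i\eta$, which might
diverge as $\eta\to0$. There is no recursion to contract their fluctuations,
but the spectral gap shows that they all have the same deterministic order of
magnitude. Dividing by it, we obtain finite ``renormalized norms'' $n_x$, which
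are measurable functions of the potential. When $V_o$ is tuned so that $\psi_o$
is a generalized eigenfunction, they satisfy the coboundary equation
\begin{equation}\label{eq:cob}
  |\psi_o(w)|=n_o/n_w .
\end{equation}

The second step is to show that~\eqref{eq:cob} is impossible if
$\psi_o\notin\ell^2$. Being measurable, $n_w$ is nearly determined by the
potential near $w$. Yet~\eqref{eq:cob} implies that a change of the potential
near $o$ has a definite effect on $n_w$, however far $w$ is. To get a
contradiction we need a distant vertex $w$ that sees a typical environment both
before and after the change. Most of the work goes into selecting this vertex.

\begin{rmk}
Theorem~\ref{thm:main} can be compared with the absence of infinite clusters in
critical percolation on the same graphs~\cite{BLPS}, whose proof also combines
mass transport with local modifications. Approximation by local functions is a
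classical way to show that a cocycle is not a coboundary, see~\cite{Sc}.
\end{rmk}

\begin{rmk}
Nonamenability is used in Propositions~\ref{prop:tight} and~\ref{prop:pair},
and the proof says nothing about Euclidean lattices. Nor does it show that
$\cL$ is a union of intervals.
\end{rmk}

On hyperbolic graphs we can adapt the fixed point argument of~\cite{Go},
which continues the Martin kernel to complex weights. This gives information on
$\cL$.

\begin{thm}\label{thm:edge}
Assume in addition that $X$ is Gromov hyperbolic, and let
$p(v)=\lambda/(\pi(v^2+\lambda^2))$. Let $I_-\subset(\rho,d)$ and
$I_+\subset(d,\infty)$ be compact intervals. If $\lambda$ is small enough, then
almost surely $H$ is purely absolutely continuous on $I_-$ and pure point on
$I_+$.
\end{thm}

The spectrum is the whole line in this case, so the spectral type changes near
the energy $d$. On trees this is due to~\cite{Ai,AW1}.

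Section~\ref{sec:prelim} collects standard facts. Theorem~\ref{thm:main} is
proved in Section~\ref{sec:sc}, and Theorem~\ref{thm:edge} in
Section~\ref{sec:edge}.

\section{Preliminaries}\label{sec:prelim}

From now on $X$ is nonamenable and unimodular, and a Borel version of $p$ is
fixed. The Lebesgue measure of $U\subseteq\R$ is written $|U|$.

\subsection{Green functions}

Let $z=E+i\eta$ with $\eta>0$, and $G=(H-z)^{-1}$. For a finite set
$B\subset X$, let $G^{(B)}$ be the resolvent of the restriction $H^{(B)}$ of
$H$ to $X\setminus B$, extended by zero. The Schur complement formula reads
\begin{equation}\label{eq:schur}
  G=G^{(B)}+\Psi_B(V_B-\Sigma_B)^{-1}\Psi_B^{T},
\end{equation}
where $V_B$ is the diagonal matrix $(V_x)_{x\in B}$,
$\Psi_B=(1-G^{(B)}A)1_B$ maps $\C^B$ to $\ell^2(X)$, and
$\Sigma_B=z-1_BA\Psi_B$ is a symmetric matrix. None of $G^{(B)}$, $\Psi_B$,
$\Sigma_B$ depends on $V_B$.

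For $B=\{x\}$ we get a vector $\psi_x$ and a number $\Sigma_x$, which do not
depend on $V_x$, with
\begin{equation}\label{eq:one}
  G\delta_x=\frac{\psi_x}{V_x-\Sigma_x},\qquad \psi_x(x)=1,\qquad
  \im\Sigma_x=\eta\|\psi_x\|^2 .
\end{equation}
For $B=\{x,y\}$, denote by $a,b$ the columns of $\Psi_B$ and write
$\Sigma_B=\bigl(\begin{smallmatrix}s&\sigma\\ \sigma&t\end{smallmatrix}\bigr)$.
Then
\begin{equation}\label{eq:two}
\begin{aligned}
  \psi_x&=a+ub, & \Sigma_x&=s+\sigma u, & u&=\psi_x(y)=\sigma/(V_y-t),\\
  \psi_y&=b+u'a, & \Sigma_y&=t+\sigma u', & u'&=\psi_y(x)=\sigma/(V_x-s).
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:det}
  V_x-\Sigma_x=(V_x-s)(1-uu'),\qquad V_y-\Sigma_y=(V_y-t)(1-uu').
\end{equation}
We keep this notation whenever a pair of vertices is under discussion.

As functions of $z$, the numbers $s,t,\sigma,a(w),b(w)$ are of bounded type in
the upper half-plane. Also $\sigma\not\equiv0$, because the leading coefficient
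of $-G(x,y)$ at $i\infty$ is the number of geodesics from $x$ to $y$. By
Fubini's theorem, almost every $E$ is therefore \emph{regular}, in the
following sense: almost surely, for all $x\ne y$ and all $w$, these numbers
have finite limits as $\eta\to0$, and the limit of $\sigma$ is not zero. Since
the potential has a density, the denominators in~\eqref{eq:one}
and~\eqref{eq:two} then have nonzero limits almost surely.

Once a regular $E$ is fixed, a superscript $\eta$ denotes a value at $E+i\eta$,
and no superscript denotes the (pointwise) limit as $\eta\to0$. We have
\begin{equation}\label{eq:mono}
  \|\psi_x^\eta\|\uparrow\|\psi_x\|\in[1,\infty]\quad\text{as }\eta\downarrow0.
\end{equation}
Indeed, monotonicity follows from the spectral theorem for $H^{(x)}$, and the
limit is at least $\|\psi_x\|$ by Fatou's lemma. If $\psi_x\in\ell^2$, then
$\psi_x^\eta-\delta_x=G^{(x)}(H^{(x)}-E)(\psi_x-\delta_x)$, which gives the
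reverse inequality.

If $\tilde V$ is obtained from $V$ by resampling one coordinate, then Jensen's
inequality gives, for any event $S$,
\begin{equation}\label{eq:resample}
  \PP(V\in S)^2\le\PP(V\in S,\ \tilde V\in S).
\end{equation}

\subsection{Spectral averaging}

Freeze the potential outside $o$, and let $\mu_v$ be the spectral measure of
$\delta_o$ when $V_o=v$. We use three classical facts, see~\cite{SW}
or~\cite[Chapter 5]{AWbook}. The absolutely continuous part of $\mu_v$ gives no
mass to $\{E:\Sigma_o(E+i0)\in\R\}$. Its singular part is carried by
$\{E:\Sigma_o(E+i0)=v\}$. Finally, $\int\mu_v\,dv$ is Lebesgue measure.

Let $\mu^{\rm sing}$ be the singular part of $\mu_{V_o}$. These facts imply
that, for any measurable $f\ge0$ depending on $E$ and on $(V_x)_{x\ne o}$,
\begin{equation}\label{eq:average}
  \E\int f\,d\mu^{\rm sing}=\int\E\bigl[f\,p(\Sigma_o)\,;\,\Sigma_o\in\R\bigr]\,dE .
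\end{equation}

\subsection{The spectral gap}

Let $P=A/d$ be the Markov operator of simple random walk. A family of functions
of $V$ indexed by vertices is \emph{equivariant} if it is almost surely
unchanged when an automorphism acts on both $V$ and the vertices. The next
lemma is well known, see for instance~\cite{LN} for its second part.

\begin{lem}\label{lem:gap}
If $\xi(x,v)\ge0$ is equivariant, then
\begin{equation}\label{eq:kesten}
  \sum_yP^k(o,y)\,\E\sum_v\xi(o,v)\xi(y,v)\le(\rho/d)^k\,\E\sum_v\xi(o,v)^2 .
\end{equation}
If $(f_x)$ is equivariant, complex-valued and square integrable, then
\begin{equation}\label{eq:gap}
  (1-\rho/d)\operatorname{Var}f_o\le\frac1{2d}\sum_{y\sim o}\E|f_o-f_y|^2 .
\end{equation}
\end{lem}
\begin{proof}
By~\eqref{eq:MTP}, the left side of~\eqref{eq:kesten} equals
$\E\langle\xi(\cdot,o),P^k\xi(\cdot,o)\rangle$. This is at most
$(\rho/d)^k\E\sum_x\xi(x,o)^2$, and we apply~\eqref{eq:MTP} again.

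Let $f_x-\E f_x=\sum_Sf_{x,S}$ be the orthogonal (Hoeffding) decomposition over
nonempty finite sets $S\subset X$, and put
$\xi(x,v)^2=\sum_{S\ni v}\E|f_{x,S}|^2/\#S$. Then
$\sum_v\xi(o,v)^2=\operatorname{Var}f_o$, and
$|\operatorname{Cov}(f_o,f_y)|\le\sum_v\xi(o,v)\xi(y,v)$ by Cauchy--Schwarz.
Thus~\eqref{eq:gap} follows from~\eqref{eq:kesten} with $k=1$.
\end{proof}

\subsection{Stable convergence}

A sequence $Y_k$ of positive random variables is \emph{tight in $(0,\infty)$}
if $\log Y_k$ is tight. It then has a subsequence that converges
\emph{stably}~\cite{JM}: there is a random probability measure $\kappa$ on
$(0,\infty)$ such that
\[
  \E\,\Phi(\omega,Y_k)\to\E\int\Phi(\omega,r)\,\kappa(dr)
\]
for all bounded $\Phi$ that are measurable in $\omega$ and continuous in $r$.
The limit $\kappa$ is almost surely unique. It does not change if $\PP$ is
replaced by an absolutely continuous finite measure. If $Y_k$ is multiplied by
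variables converging in probability to some $Y>0$, then $\kappa$ is dilated
by $Y$.

\section{Absence of singular continuous spectrum}\label{sec:sc}

Theorem~\ref{thm:main} follows from a statement at fixed energy.

\begin{thm}\label{thm:fixed}
Let $E$ be a regular energy at which $\Sigma_o$ is real with positive
probability. Then $\Sigma_o$ is almost surely real. If moreover
$0<\E\,p(\Sigma_o)<\infty$, then $\psi_o\in\ell^2(X)$ almost surely.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cL$ be the set of $E$ at which $\Sigma_o(E+i0)$ exists and is real with
positive probability. By~\eqref{eq:average}, $\mu^{\rm sing}$ is almost surely
carried by $\cL$. By the first part of Theorem~\ref{thm:fixed} and Fubini's
theorem, the absolutely continuous part almost surely gives no mass to $\cL$.

Taking $f=1$ in~\eqref{eq:average} shows that $\E\,p(\Sigma_o)<\infty$ for
almost every $E\in\cL$. Now let $f$ be the indicator function of
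$\{\sup_\eta\|\psi_o^\eta\|=\infty\}$. The right side of~\eqref{eq:average}
vanishes, by Theorem~\ref{thm:fixed} and~\eqref{eq:mono}. Hence, almost surely,
for $\mu^{\rm sing}$-almost every $E$ the vectors $\psi_o^\eta$ are bounded and
$(H-E-i\eta)\psi_o^\eta=(V_o-\Sigma_o^\eta)\delta_o$ tends to $0$. A weak limit
point takes the value $1$ at $o$, so it is an eigenvector. As there are only
countably many eigenvalues, $\mu^{\rm sing}$ is atomic. The same conclusions
hold for every $\delta_x$, and these vectors span $\ell^2(X)$.
\end{proof}

For the rest of this section we fix $E$ as in Theorem~\ref{thm:fixed}. The
parameter $\eta$ runs through a sequence tending to $0$, from which we will
extract subsequences.

\subsection{Renormalized norms}

Let $q_\eta$ be a median of $\|\psi_o^\eta\|$, and let
$N_x^\eta=\|\psi_x^\eta\|/q_\eta$.

\begin{prop}\label{prop:tight}
The sequence $N_o^\eta$ is tight in $(0,\infty)$. For any pair $x\ne y$, so is
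$(\|a^\eta\|+\|b^\eta\|)/q_\eta$.
\end{prop}
\begin{proof}
Fix $x\ne y$. We claim that $\|\psi_x^\eta\|/(\|a^\eta\|+\|b^\eta\|)$ is tight
in $(0,\infty)$. It is at most $1+|u^\eta|$, which converges. For the lower
bound, resample $V_y$ and mark the new quantities with a tilde.
Solving~\eqref{eq:two} for $a^\eta$ and $b^\eta$ gives
\[
  \|\psi_x^\eta\|+\|\tilde\psi_x^\eta\|\ge
  \frac{|u^\eta-\tilde u^\eta|}{1+|u^\eta|+|\tilde u^\eta|}\,(\|a^\eta\|+\|b^\eta\|).
\]
The fraction has an almost surely positive limit, since $\sigma\ne0$. The claim
follows from~\eqref{eq:resample}.

By symmetry, $\log\|\psi_x^\eta\|-\log\|\psi_y^\eta\|$ is tight. Apply
\eqref{eq:gap} to $f_x=\exp(i\tau\log\|\psi_x^\eta\|)$. We find that
$|\E f_o|^2\to1$ as $\tau\to0$, uniformly in $\eta$. This is the characteristic
function of the difference of two independent copies of $\log\|\psi_o^\eta\|$,
so this difference is tight. Hence $\log\|\psi_o^\eta\|$ is tight around its
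median. The last assertion now follows from the claim.
\end{proof}

Since $\im\Sigma_o^\eta=\eta q_\eta^2(N_o^\eta)^2$ tends to $0$ with positive
probability, we get $\eta q_\eta^2\to0$. Thus all $\Sigma_x$ are almost surely
real, which is the first part of Theorem~\ref{thm:fixed}. As $\im G^\eta$ is a
nonnegative operator, all $G(x,y)$ are real, and so are $s,t,\sigma,a,b$. In
the same way, if $\psi_o\notin\ell^2$ with positive probability, then
$q_\eta\to\infty$, and $\psi_o\notin\ell^2$ almost surely. We therefore assume
\begin{equation}\label{eq:assume}
  0<\E\,p(\Sigma_o)<\infty\qquad\text{and}\qquad\psi_o\notin\ell^2\text{ almost surely},
\end{equation}
and look for a contradiction.

After extraction, $N_o^\eta$ converges stably. By transitivity, each $N_x^\eta$
then converges stably to some $\kappa_x$. Let $n_x\in(0,\infty)$ be the
smallest median of $\kappa_x$. The family $(n_x)$ is equivariant, and $n_x$ is
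a measurable function of $(V_w)_{w\ne x}$.

We define a finite measure $\PP_x$ on potentials as follows: give
$(V_w)_{w\ne x}$ its original law weighted by $p(\Sigma_x)$, and set
$V_x=\Sigma_x$. Under $\PP_x$, the function $\psi_x$ is a generalized
eigenfunction of $H$. Almost sure statements, tightness and stable convergence
pass from $\PP$ to $\PP_x$ for quantities that do not depend on $V_x$.

\begin{lem}\label{lem:cocycle}
The measures $\PP_x$ are equivalent, with $\PP_y=\psi_x(y)^2\,\PP_x$. Almost
everywhere for these measures,
\[
  \psi_x=\psi_x(y)\,\psi_y,\qquad n_x=|\psi_x(y)|\,n_y .
\]
Moreover, $\|\psi_x^\eta-\psi_x(y)\psi_y^\eta\|/\|\psi_x^\eta\|\to0$ in
$\PP_x$-measure.
\end{lem}
\begin{proof}
Freeze the potential outside $\{x,y\}$. By~\eqref{eq:two}, both $\PP_x$ and
$\PP_y$ are carried by the hyperbola
\begin{equation}\label{eq:hyperbola}
  V_x=s+\sigma u,\qquad V_y=t+\sigma/u\qquad(u\in\R\setminus\{0\}),
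\end{equation}
on which $\psi_x(y)=u$ and $\psi_y(x)=1/u$. In the parameter $u$, the measure
$\PP_x$ is $p(V_x)p(V_y)|dV_y|$, that is,
\begin{equation}\label{eq:density}
  p(s+\sigma u)\,p(t+\sigma/u)\,|\sigma|\,u^{-2}\,du .
\end{equation}
The measure $\PP_y$ is $p(V_x)p(V_y)|dV_x|$, which is $u^2$
times~\eqref{eq:density}. Also $\psi_x=a+ub=u\psi_y$. Next,
\[
  \psi_x^\eta-u\psi_y^\eta=(1-u\,u'^{\eta})\,a^\eta+(u^\eta-u)\,b^\eta ,
\]
and both coefficients tend to $0$ on the hyperbola. With
Proposition~\ref{prop:tight}, this proves the last assertion. In particular
$N_x^\eta/N_y^\eta\to|u|$ in measure. Under $\PP_x$, which is equivalent to
$\PP_y$, the two sequences converge stably to $\kappa_x$ and $\kappa_y$. So
$\kappa_x$ is the dilate of $\kappa_y$ by $|u|$, and $n_x=|u|n_y$.
\end{proof}

\subsection{Selecting a distant vertex}

We work under $\PP_o$. For each $\eta$, let
\[
  M(w,v)=\frac{|G^\eta(v,w)|^2}{\|G^\eta\delta_w\|^2}
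        =\frac{|\psi_w^\eta(v)|^2}{\|\psi_w^\eta\|^2},\qquad
  Z(v)=\sum_w\psi_o(w)^2M(w,v).
\]
The kernel $M$ is stochastic. By Lemma~\ref{lem:cocycle} and~\eqref{eq:MTP},
\[
  \int Z(v)\,d\PP_o=\sum_w\int M(w,v)\,d\PP_w=\sum_w\int M(v,w)\,d\PP_v=\E\,p(\Sigma_o),
\]
so $Z(v)$ is finite almost everywhere. With the convention $0/0=0$, set
\[
  h(v)=\frac{M(o,v)}{Z(v)}\in[0,1],\qquad
  Q^\eta(w)=\psi_o(w)^2\sum_vh(v)M(w,v).
\]
Then $Q^\eta$ is a probability distribution on $X$. It corresponds to one step
of $M$ from $o$, followed by one step of the reversed kernel. The next lemma
says that the resulting vertex sees a typical environment and is far from $o$.

\begin{lem}\label{lem:Q}
For any equivariant family of events $(\cB_w)$,
\begin{equation}\label{eq:stationary}
  \int\sum_wQ^\eta(w)1_{\cB_w}\,d\PP_o=\PP_o(\cB_o).
\end{equation}
For each fixed $w$, $\int Q^\eta(w)\,d\PP_o\to0$ as $\eta\to0$.
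\end{lem}
\begin{proof}
Define $Q_x$ as $Q^\eta$, with base point $x$ instead of $o$. Since $\psi_x$
and $\psi_w$ are proportional, $Q_x(w)=\psi_x(w)^2Q_w(x)$. Thus
$Q_x(w)\PP_x=Q_w(x)\PP_w$. The left side of~\eqref{eq:stationary} is therefore
$\sum_w\int Q_w(o)1_{\cB_w}\,d\PP_w$. By~\eqref{eq:MTP}, this equals
$\sum_w\int Q_o(w)1_{\cB_o}\,d\PP_o=\PP_o(\cB_o)$.

By the last assertion of Lemma~\ref{lem:cocycle},
$\sum_v|M(w,v)-M(o,v)|\to0$ in measure. Hence
$Q^\eta(w)-\psi_o(w)^2Q^\eta(o)\to0$ in measure. Summing over a finite set $F$
gives $Q^\eta(o)\sum_{w\in F}\psi_o(w)^2\le1+o(1)$. As $\psi_o\notin\ell^2$, it
follows that $Q^\eta(o)$, and then $Q^\eta(w)$, tends to $0$ in measure. We
conclude by bounded convergence.
\end{proof}

\subsection{A modification that affects all distant vertices}

We now apply~\eqref{eq:two} to a pair $o,y$, where $y$ remains to be chosen.
Let $\cF$ be the $\sigma$-algebra of the potential outside $\{o,y\}$. Along the
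hyperbola~\eqref{eq:hyperbola}, each $\psi_o(w)$ is an affine function of $u$.
We will arrange that $n_o$ is comparable to $1+|u|$ on a long interval, which
the modulus of a real affine function cannot be.

\begin{lem}\label{lem:far}
As $y\to\infty$, the variables $u$, $u'$ and $\sigma$ tend to $0$ in
$\PP$-probability. For any Borel set $J\subseteq\R$ and any real $r\ne0$, so do
\[
  1_J(s+\sigma r)-1_J(\Sigma_o)\qquad\text{and}\qquad1_J(t+\sigma/r)-1_J(\Sigma_y).
\]
\end{lem}
\begin{proof}
The variable $\Sigma_o$ is a limit in probability of functions of finitely many
coordinates. So resampling $V_y$ changes it by an amount that tends to $0$ in
probability. By~\eqref{eq:two}, this amount is $u\tilde u(\tilde V_y-V_y)$.
Hence $u\tilde u\to0$, and $u\to0$ by~\eqref{eq:resample}. By transitivity,
$u'\to0$. The law of $V_y-\Sigma_y$ does not depend on $y$, so $V_y-t$ is tight
by~\eqref{eq:det}. Thus $\sigma=u(V_y-t)\to0$, and $s+\sigma r\to\Sigma_o$.

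To handle $1_J$, we may pass to a subsequence of vertices $y$ along which the
last convergence is almost sure. Fix a neighbor $x$ of $o$ and freeze all
coordinates except $V_x$. For $\eta>0$, the resolvent $G^{(\{o,y\})}$ is an
affine function of $1/(V_x-\zeta)$ for some $\zeta$, by~\eqref{eq:schur}.
Therefore $s^\eta+\sigma^\eta r$, and its limit $s+\sigma r$, are fractional
linear functions of $V_x$, possibly constant. The function $\Sigma_o$ is
fractional linear and nonconstant, by~\eqref{eq:two} for the pair $o,x$.
Convergence at three points then implies $C^1$ convergence on compact sets
avoiding the pole of the limit. Since the limit is a local diffeomorphism,
$1_J(s+\sigma r)\to1_J(\Sigma_o)$ in measure for the law of $V_x$. The
statement at $y$ follows by transitivity.
\end{proof}

For $L\ge1$, let $\cO^\eta\in\cF$ be the event that, for all
$\alpha_1,\alpha_2\in\C$,
\[
  L^{-1}q_\eta(|\alpha_1|+|\alpha_2|)\le\|\alpha_1a^\eta+\alpha_2b^\eta\|
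  \le Lq_\eta(|\alpha_1|+|\alpha_2|).
\]
We also set $K=50L^2$, $I=[-K,K]$ and $\varepsilon=1/(12L^2)$.

\begin{prop}\label{prop:pair}
One can choose $L$, a vertex $y\neq o$, an event $\cG\in\cF$, an
$\cF$-measurable random set $U\subseteq I$, a constant $c_1>0$ and a
subsequence of values of $\eta$, so that:
\begin{enumerate}
\item On $\cG$, one has $|I\setminus U|\le\varepsilon$, and the density
  in~\eqref{eq:density} is at least $c_1$ on $U$.
\item $\PP_o$-almost everywhere on $\cG$, one has $L^{-1}\le n_o/(1+|u|)\le L$.
\item $\liminf_\eta\PP(\cG\cap\cO^\eta)>0$.
\end{enumerate}
\end{prop}
\begin{proof}
By~\eqref{eq:assume}, there is $c_0>0$ such that $J=\{p\ge c_0\}$ satisfies
$\beta:=\PP(\Sigma_o\in J)^2>0$. Choose $L_0$ such that
$\PP(N_o^\eta\notin[1/L_0,L_0])\le\beta/32$ for all $\eta$. Let
$\gamma^\eta_y=|\langle\psi_o^\eta,\psi_y^\eta\rangle|/(\|\psi_o^\eta\|\|\psi_y^\eta\|)$.
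By~\eqref{eq:two}, there is $L$, depending only on $L_0$, such that $\cO^\eta$
holds whenever $N_o^\eta,N_y^\eta\in[1/L_0,L_0]$ and
$\gamma_y^\eta,|u^\eta|,|u'^\eta|\le1/2$.

Inequality~\eqref{eq:kesten} for $\xi(x,v)=|\psi_x^\eta(v)|/\|\psi_x^\eta\|$
gives
\[
  \sum_yP^k(o,y)\liminf_\eta\E\,\gamma_y^\eta\le(\rho/d)^k .
\]
As $P^k(o,\cdot)$ leaves every finite set, $\liminf_\eta\E\,\gamma_y^\eta$
tends to $0$ along some sequence $y\to\infty$. Together with
Lemma~\ref{lem:far}, this yields arbitrarily distant vertices $y$ with
\begin{equation}\label{eq:O}
  \limsup_\eta\PP(\cO^\eta)\ge1-\beta/8 .
\end{equation}

Let $U=\{r\in I\setminus\{0\}:s+\sigma r\in J,\ t+\sigma/r\in J\}$.
Approximation by local events shows that
$\PP(\Sigma_o\in J,\Sigma_y\in J)\to\beta$ as $y\to\infty$. By
Lemma~\ref{lem:far} and dominated convergence in $r$, we get
$\PP(|I\setminus U|\le\varepsilon)>\beta/2$ for all distant $y$. Fix such a $y$
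that also satisfies~\eqref{eq:O}.

Along a subsequence, $1_{\cO^\eta}$ converges weakly in $L^2$ to an
$\cF$-measurable $\theta\in[0,1]$ with $\E\theta\ge1-\beta/8$. Then
$\PP(\theta\le1/2)\le\beta/4$. So the event
\[
  \cG=\{\theta>1/2,\ |I\setminus U|\le\varepsilon,\ |\sigma|\ge\sigma_0\}
\]
has positive probability for small $\sigma_0>0$. Item 1 holds with
$c_1=c_0^2\sigma_0K^{-2}$, and item 3 holds because
$\PP(\cG\cap\cO^\eta)\to\E[1_{\cG}\theta]>0$.

On $\cO^\eta$ we have $N_o^\eta/(1+|u^\eta|)\in[1/L,L]$. Stable convergence
implies that, almost surely, $\kappa_o$ gives mass at least $\theta$ to the
closed interval $[(1+|u|)/L,L(1+|u|)]$. On $\cG$ this interval therefore
contains the median $n_o$. This statement does not involve $V_o$, so it passes
to $\PP_o$.
\end{proof}

We fix these objects. For $R\ge1$, let
\[
  n_w^R=\tan\E\bigl[\arctan n_w\bigm|V_x,\ 0<\dist(x,w)\le R\bigr],\qquad
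  \cB_w^R=\{n_w/n_w^R\notin[1/2,2]\}.
\]
These events are equivariant, and martingale convergence gives
\begin{equation}\label{eq:lusin}
  \PP_o(\cB_o^R)\to0\quad\text{as }R\to\infty .
\end{equation}
Let $F_R$ be the finite set of vertices within distance $R$ of $\{o,y\}$.

In the next two lemmas, the potential outside $\{o,y\}$ is frozen (a null set
of choices being excluded), and $(V_o,V_y)$ is given by~\eqref{eq:hyperbola}.
Statements that hold $\PP_o$-almost everywhere then hold for almost every
$u\in U$.

\begin{lem}\label{lem:pivotal}
On $\cG$, for every $w\notin F_R$, the set of $u\in U$ for which $\cB_w^R$
occurs has measure at least $\varepsilon$.
\end{lem}
\begin{proof}
The real numbers $\alpha_1=n_w^Ra(w)$ and $\alpha_2=n_w^Rb(w)$ do not depend on
$u$. Let $f(u)=|\alpha_1+\alpha_2u|/(1+|u|)$. We have
$n_o=|a(w)+ub(w)|\,n_w$ by Lemma~\ref{lem:cocycle}. So, by item 2 of
Proposition~\ref{prop:pair}, $\cB_w^R$ occurs for almost every $u\in U$ such
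that $f(u)\notin[1/(2L),2L]$. It suffices to check that the latter condition
holds on a subset of $I$ of measure $2\varepsilon$.

If $\max(|\alpha_1|,|\alpha_2|)>6L$, then $f>2L$ on $[1/2,1]$ or on
$[-1,-1/2]$. Suppose that this maximum is at most $6L$. If
$|\alpha_2|<1/(8L)$, then $f\le1/(4L)$ for $|u|\ge48L^2$. Otherwise $f$
vanishes at a point of $[-48L^2,48L^2]$, and $f<1/(2L)$ at distance less than
$\varepsilon$ from this point.
\end{proof}

\subsection{Stability of the selection}

Lemma~\ref{lem:pivotal} does not yet contradict~\eqref{eq:stationary}
and~\eqref{eq:lusin}. Indeed $Q^\eta$ depends on $u$, and it could select $w$
only for those $u$ at which $\cB_w^R$ fails. We now rule this out. We indicate
the dependence on $u$ by writing $M_u$, $h_u$ and $Q_u$. Let
\[
  \cG^\eta=\cG\cap\cO^\eta\cap\{|\sigma^\eta-\sigma|+|t^\eta-t|\le|\sigma|/2\}.
\]
The probability of the last event tends to $1$, so
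$\liminf_\eta\PP(\cG^\eta)>0$.

\begin{lem}\label{lem:stable}
There is $c_2\in(0,1)$, depending only on $L$, with the following property. On
$\cG^\eta$, there are numbers $0\le\nu(w)\le\int_UQ_u(w)\,du$ such that
$\sum_w\nu(w)\ge c_2$ and
\[
  \int_WQ_u(w)\,du\ge c_2\,\nu(w)
\]
for every $w\in X$ and every measurable $W\subseteq U$ with $|W|\ge\varepsilon$.
\end{lem}
\begin{proof}
In this proof, constants depend only on $L$. If $f$ is a polynomial of degree
at most $3$ with values in a Hilbert space, then
\begin{equation}\label{eq:remez}
  \bigl|\{u\in I:\|f(u)\|<\delta\sup\nolimits_I\|f\|\}\bigr|\le C\delta^{1/3}.
\end{equation}
This is Remez's inequality~\cite[Section 5.1]{BE}, applied to the real part of
the scalar product of $f$ with its value at a maximum point of $\|f\|$.

\emph{Step 1: dependence on $u$.} Let $\cE$ be the plane spanned by $a^\eta$
and $b^\eta$, and let $2m(v)$ be the squared norm of the projection of
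$\delta_v$ on $\cE$. Then $m$ is a probability distribution on $X$, and
$2m(v)$ is the maximum of $|e(v)|^2$ over unit vectors $e\in\cE$.

With $B=\{o,y\}$, let $D(u)$ be the constant multiple of
$u\det(V_B-\Sigma_B^\eta)$ such that $\sup_I|D|=1$. Both $D$ and
$D\cdot(V_B-\Sigma_B^\eta)^{-1}$ are polynomials in $u$ of degree at most $2$.
By~\eqref{eq:schur},
\[
  f_w(u):=D(u)\,G^\eta\delta_w=D(u)\,r_w+e_w(u),
\]
where $r_w\perp\cE$ does not depend on $u$, and $e_w$ is an $\cE$-valued
polynomial of degree at most $2$. We have
$M_u(w,v)=|f_w(u)(v)|^2/\|f_w(u)\|^2$.

By~\eqref{eq:two} and~\eqref{eq:hyperbola}, $\psi_o^\eta$ is proportional to
$a^\eta+u\hat b$, where
$\hat b=(\sigma^\eta b^\eta+(t-t^\eta)a^\eta)/\sigma$. On $\cG^\eta$, this
vector has norm at most $2KLq_\eta$ for $u\in I$, and
\[
  \sup_{u\in I}|a^\eta(v)+u\hat b(v)|\ge\tfrac12\max(|a^\eta(v)|,|b^\eta(v)|)
  \ge\frac{q_\eta}{2L}\sqrt{2m(v)} .
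\]
Thus~\eqref{eq:remez} gives, for all $v$,
\begin{equation}\label{eq:Mm}
  |\{u\in I:M_u(o,v)<\delta\,m(v)\}|\le C\delta^{1/6}.
\end{equation}

\emph{Step 2: definition of $\nu$.} We have no control on the dependence of $h$
on $u$, so we keep only the pairs $(u,v)$ where $h$ is nearly as small as it
gets. Let $\tau=\varepsilon/100$, and give $U\times X$ the measure
$du\otimes m$. Choose $h^*$ such that $\{h_u(v)<h^*\}$ has measure at most
$\tau$ and $\{h_u(v)\le h^*\}$ has measure at least $\tau$. For each $v$,
choose $h^*(v)$ in the same way for the function $u\mapsto h_u(v)$ on $U$.

Put $l_v=|\{u\in U:h_u(v)\le h^*\}|\le2K$. The set
$\{h_u(v)\le\min(h^*,h^*(v))\}$ has measure at least
$\sum_vm(v)\min(\tau,l_v)\ge\tau^2/(2K)$. Remove from it the pairs for which
$|D(u)|<\delta$ or $M_u(o,v)<\delta m(v)$. By~\eqref{eq:remez}
and~\eqref{eq:Mm}, we can fix $\delta>0$ so that the remaining set $\cC$ has
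measure at least $\tau^2/(4K)$. Write $\pi_u(w)=(a(w)+ub(w))^2$, and define
\[
  \nu(w)=\int_U\sum_v1_{\cC}(u,v)\,h_u(v)\,\pi_u(w)M_u(w,v)\,du .
\]
Then $\nu(w)\le\int_UQ_u(w)\,du$, and
\[
  \sum_w\nu(w)=\int_U\sum_v1_{\cC}(u,v)M_u(o,v)\,du\ge\delta\tau^2/(4K).
\]

\emph{Step 3: the lower bound.} Fix $\delta_1>0$ for which the right side
of~\eqref{eq:remez} is at most $\tau$. We distinguish two cases.

Suppose first that $\delta_1\sup_I\|e_w\|<4\|r_w\|$. Then
$\|f_w(u)\|\le C\|r_w\|$ on $I$, while $\|f_w(u)\|\ge\delta\|r_w\|$ when
$|D(u)|\ge\delta$. Let
$T(v)=\sup_{u\in I}\pi_u(w)|f_w(u)(v)|^2/\|r_w\|^2$. By the definition of $\cC$,
\[
  \nu(w)\le2K\delta^{-2}\sum_vh^*(v)T(v).
\]
For each $v$, apply~\eqref{eq:remez} to the polynomial
$(a(w)+ub(w))f_w(u)(v)$. Outside a set of $u$ of measure $2\tau$, we have both
$h_u(v)\ge h^*(v)$ and $\pi_u(w)M_u(w,v)\ge cT(v)$. Integrating over $W$ and
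summing over $v$ gives
$\int_WQ_u(w)\,du\ge c(\varepsilon-2\tau)\sum_vh^*(v)T(v)$, as required.

Suppose now that $\delta_1\sup_I\|e_w\|\ge4\|r_w\|$. Let
$\pi^*=\sup_{u\in I}\pi_u(w)$. Since $h\le h^*$ on $\cC$ and $M_u$ is
stochastic, $\nu(w)\le2K\pi^*h^*$. Let $S_u=\{v:h_u(v)<h^*\}$.
By~\eqref{eq:remez} and Markov's inequality, outside a set of $u\in U$ of
measure $18\tau$ we have
\[
  \|e_w(u)\|\ge4\|r_w\|,\qquad\pi_u(w)\ge\delta_1^2\pi^*,\qquad m(S_u)\le1/16 .
\]
For such $u$,
\[
  \sum_{v\in S_u}M_u(w,v)\le\frac{2\|r_w\|^2}{\|e_w(u)\|^2}+4m(S_u)\le\frac38 ,
\]
and hence $Q_u(w)\ge\delta_1^2\pi^*h^*/2$. Integration over $W$ finishes the
proof.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:fixed}]
Fix $R$. On $\cG^\eta$, Lemmas~\ref{lem:pivotal} and~\ref{lem:stable} give
\[
  \int_U\Bigl(\sum_{w\notin F_R}Q_u(w)1_{\cB_w^R}+\sum_{w\in F_R}Q_u(w)\Bigr)du
  \ge c_2\sum_w\nu(w)\ge c_2^2 .
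\]
The density of $\PP_o$ in the variable $u$ is at least $c_1$ on $U$.
Integrating over $\cG^\eta$ and using~\eqref{eq:stationary}, we obtain
\[
  \PP_o(\cB_o^R)+\sum_{w\in F_R}\int Q^\eta(w)\,d\PP_o\ge c_1c_2^2\,\PP(\cG^\eta).
\]
As $\eta\to0$, the finite sum tends to $0$ by Lemma~\ref{lem:Q}. Therefore
$\PP_o(\cB_o^R)$ is bounded below by a positive constant independent of $R$.
This contradicts~\eqref{eq:lusin}, so~\eqref{eq:assume} is impossible.
\end{proof}

\section{Location of the transition on hyperbolic graphs}\label{sec:edge}

In this section $X$ is also hyperbolic, and $p$ is the Cauchy density of
Theorem~\ref{thm:edge}. For $|z|>\rho$, let
\[
  g_z(x,y)=(z-A)^{-1}(x,y)=\sum_{k\ge0}z^{-k-1}A^k(x,y).
\]
We write $(v|w)_y=(\dist(v,y)+\dist(w,y)-\dist(v,w))/2$. For real $r>\rho$,
concatenation of paths gives $g_r(v,w)\ge c\,g_r(v,y)g_r(y,w)$. In particular,
moving an argument of $g_r$ by a bounded distance changes it by a bounded
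factor (Harnack's inequality). Ancona's inequality~\cite{An} states that, for
every $D$, there is $C=C(r,D)$ such that
\begin{equation}\label{eq:ancona}
  g_r(v,w)\le C\,g_r(v,y)\,g_r(y,w)\qquad\text{whenever }(v|w)_y\le D .
\end{equation}

\subsection{Analytic continuation of the Martin kernel}

The proof of the next proposition follows~\cite[Section 4]{Go}. The normalized
Green functions behind a sequence of barriers form a fixed point of one
nonlinear operator, which acts on a space defined by a slightly larger Green
function.

\begin{prop}\label{prop:complex}
Let $E>\rho$. There is $C$ such that, for all complex $z$ close enough to $E$
and all $x\in X$,
\[
  |g_z(o,x)|\ge e^{-C|z-E|(1+\dist(o,x))}\,g_E(o,x).
\]
\end{prop}
\begin{proof}
Fix $r\in(\rho,E)$. No constant below depends on $x$. Let $x_0=o,\dots,x_n=x$
be a geodesic, and $\Omega_k=\{v:(v|x)_o\le k\}$. By tree approximation, there
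is $D_0$ such that $(v|w)_{x_k}\le D_0$ if $v\in\Omega_k$ and
$w\notin\Omega_{k+D_0}$, and such that $(w|x)_{x_k}\le D+D_0$ if
$w\in\Omega_{k+D}$.

Take a large integer $D>D_0+1$, and put $m=\lfloor n/D\rfloor$ and
$y_j=x_{jD}$. For $j<m$ and $v\in\Omega_{jD}$, let $F_j^z(v,w)$ be the sum of
$z^{-\text{length}}$ over paths from $v$ stopped at their first exit from
$\Omega_{(j+1)D-1}$, with exit point $w$. Such a $w$ lies in $\Omega_{(j+1)D}$.
Set
\[
  T_j^z(v,w)=F_j^z(v,w)\frac{g_E(w,x)}{g_E(v,x)},\qquad
  \varphi^z(v)=\frac{g_z(v,x)}{g_E(v,x)} .
\]
Then $\varphi^z=T_j^z\varphi^z$ on $\Omega_{jD}$, and $T_j^E$ is stochastic.
Let $Y_j$ be the Banach space of functions on $\Omega_{jD}$ with norm
$\sup|f|/W_j$, where $W_j=g_r(\cdot,y_j)/g_E(\cdot,y_j)\ge1$.

Let $r'\in\{r,E\}$ and $|z|\ge r'$. By~\eqref{eq:ancona},
\begin{equation}\label{eq:F}
  |F_j^z(v,w)|\le C\,g_{r'}(v,y_j)\,g_{r'}(y_j,w),
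\end{equation}
with $C$ independent of $D$. The inequalities of Ancona and Harnack also give
$g_E(w,x)W_{j+1}(w)\le C_D\,g_r(w,y_j)g_E(y_j,x)$. Since
$g_r(y_j,\cdot)\in\ell^2$, we get
\[
  \sum_w|T_j^z(v,w)|\,W_{j+1}(w)\le C_D\,g_{r'}(v,y_j)/g_E(v,y_j).
\]
So $T_j^z:Y_{j+1}\to Y_j$ is uniformly bounded and holomorphic on $|z|>r$, and
$T_j^E$ maps $Y_{j+1}$ boundedly into $\ell^\infty$.

By~\eqref{eq:F}, the paths from $v$ to $y_j$ that leave $\Omega_{(j+1)D-1}$
contribute to $g_E(v,y_j)$ a fraction at most
$C\sum_{\dist(w,y_j)>D-1}g_E(y_j,w)^2$. We fix $D$ so that this is less than
$1/2$. Considering the paths that visit $y_j$ before their exit, we get
$F_j^E(v,w)\ge c\,g_E(v,y_j)F_j^E(y_j,w)$. With~\eqref{eq:ancona}, this gives
$T_j^E(v,\cdot)\ge c\,T_j^E(y_j,\cdot)$. Hence $T_j^E$ contracts the
oscillation of bounded functions by a factor $1-c$.

On $\prod_{j\le m}Y_j$, with the maximum norm, define
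\[
  (\cT_zf)_j=\frac{T_j^zf_{j+1}}{(T_j^zf_{j+1})(y_j)}\quad(j<m),\qquad
  (\cT_zf)_m=\frac{\varphi^z}{\varphi^z(y_m)} .
\]
As $\dist(y_m,x)<D$, the function $\varphi^z$ is uniformly bounded in $Y_m$. By
Cauchy's estimates, the denominators are $1+O(|z-E|+\|f-1\|)$. So
$(z,f)\mapsto\cT_zf$ is holomorphic and uniformly bounded on a ball of fixed
radius around $(E,1)$, and $\cT_E1=1$.

The $k$-th power of the differential of $\cT_E$ at $1$ sends $f$ to the family
whose $j$-th component is $T_j^E\cdots T_{j+k-1}^Ef_{j+k}$ minus its value at
$y_j$ (or zero if $j+k>m$). Its norm is thus at most $C(1-c)^k$. The implicit
function theorem applies with uniform constants, and gives a fixed point
$f^z=1+O(|z-E|)$ of $\cT_z$. By downward induction on $j$, the restriction of
$\varphi^z$ to $\Omega_{jD}$ is a multiple of $f_j^z$, and
\[
  \varphi^z(o)=\varphi^z(y_m)\prod_{j<m}(T_j^zf_{j+1}^z)(y_j).
\]
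Each of the $m+1$ factors is $1+O(|z-E|)$.
\end{proof}

\subsection{The two phases}

We use the standard a priori bound for bounded densities~\cite{AM,AWbook}: for
$0<\gamma<1$, the moments $\E|G(x,y)|^\gamma$ are bounded uniformly in $x$, $y$
and $z$. The next lemma is a form of the resonance argument of~\cite{AW1,AW2}.
It is short because, by Theorem~\ref{thm:fixed}, only square summable Green
functions need to be excluded.

\begin{lem}\label{lem:resonance}
Let $E>\rho$ be regular. If $g_{E+i\lambda}(o,\cdot)\notin\ell^\gamma$ for some
$\gamma>1$, then $E\notin\cL$.
\end{lem}
\begin{proof}
Let $\eta>0$, and replace the potential by $-i\lambda$ outside a finite set.
The Green function is then bounded by $1/\eta$ and holomorphic in each
remaining variable in the lower half-plane, where $p$ is the harmonic measure
of $-i\lambda$. By subharmonicity, the expected logarithm of its modulus is at
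least $\log|g_{E+i\eta+i\lambda}(o,x)|$. Let the finite set increase to $X$, so
that the resolvents converge strongly, and then let $\eta\to0$. Fatou's lemma
and the a priori bound give
\[
  \E\log|G(o,x)|\ge\log|g_{E+i\lambda}(o,x)|,\qquad\E\log^+|G(o,x)|\le C .
\]

Take $1<\gamma'<\gamma$. The finite sets
$S=\{x:|g_{E+i\lambda}(o,x)|\ge\delta\}$ satisfy $\delta^{\gamma'}\#S\to\infty$
along some sequence $\delta\to0$. The two inequalities above imply
$\PP(|G(o,x)|\ge\delta^{\gamma'})\ge c>0$ for $x\in S$ and small $\delta$.

Suppose that $E\in\cL$. As $p$ is positive and bounded,
Theorem~\ref{thm:fixed} shows that $\Sigma_x\in\R$ and $\psi_x\in\ell^2$. Since
$G(o,x)=\psi_x(o)G(x,x)$, there is $k$, independent of $\delta$, such that the
event
\[
  \{|\Sigma_x|\le k,\ \|\psi_x\|\le k,\ |\psi_x(o)|\ge\delta^{\gamma'}/k\}
\]
has probability at least $c/2$ for $x\in S$. It does not depend on $V_x$. Call
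$x\in S$ \emph{resonant} if this event occurs and $|V_x-\Sigma_x|\le1/\#S$. The
number $N$ of resonant vertices satisfies $\E N\ge c'>0$.

At most $8k^2N$ ordered pairs $x,y$ of resonant vertices have
$|\psi_x(y)|\ge1/2$ or $|\psi_y(x)|\ge1/2$. For the other resonant pairs,
\eqref{eq:det} forces $|V_x-s|\le2/\#S$ and $|V_y-t|\le2/\#S$, which has
probability $O((\#S)^{-2})$. Thus $\E N^2\le8k^2\E N+C$, and $\PP(N>0)$ is
bounded below. A resonant vertex has $|G(o,x)|\ge\delta^{\gamma'}\#S/k$. So
$G(o,\cdot)$ is unbounded with positive probability, contradicting
$\psi_o\in\ell^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Let $E\in I_-$, and choose $\gamma>1$ with $E^\gamma<d$. We have
$g_E(o,x)\ge E^{-k-1}A^k(o,x)$, and the numbers $A^k(o,x)$ are nonnegative
integers with sum $d^k$. By Proposition~\ref{prop:complex},
\[
  \sum_x|g_z(o,x)|^\gamma\ge\bigl(e^{C|z-E|}E\bigr)^{-\gamma(k+1)}d^k
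\]
for all $k$. Hence $g_z(o,\cdot)\notin\ell^\gamma$ for $z$ in a complex
neighborhood of $E$. Finitely many such neighborhoods cover $I_-+i\lambda$ for
all small $\lambda$. By Lemma~\ref{lem:resonance}, $I_-\cap\cL$ is then a null
set, and~\eqref{eq:average} shows that there is no singular spectrum in $I_-$.

On $I_+$ we use the argument of~\cite{AM,Ai}. Choose $\gamma<1$ and $d'$ with
$d<d'<(\min I_+)^\gamma$. The measure $|v-\zeta|^{-\gamma}p(v)\,dv$ has total
mass at least $\frac12(1+|\zeta|)^{-\gamma}$ for $\lambda\le1$, and gives mass
at most $C_\delta\lambda(1+|\zeta|)^{-\gamma}$ to $\{|v|>\delta\}$. So for
small $\lambda$,
\[
  \E\frac{|V_x-z|^\gamma}{|V_x-\zeta|^\gamma}\ge d'\,\E\frac1{|V_x-\zeta|^\gamma}
  \qquad(\zeta\in\C,\ \operatorname{Re}z\in I_+).
\]
For $x\ne o$ we have $(V_x-z)G(x,o)=-\sum_{y\sim x}G(y,o)$.
By~\eqref{eq:one}, the bounded function $f(x)=\E|G(x,o)|^\gamma$ therefore
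satisfies $d'f\le Af+C\delta_o$. Iteration shows that $\sum_xf(x)$ is bounded
uniformly in $\eta$, and hence so is $\E\|G\delta_o\|^\gamma$. Thus
$\im G(o,o)=\eta\|G\delta_o\|^2\to0$ almost surely, for each $E\in I_+$. There
is no absolutely continuous spectrum in $I_+$, and $H$ is pure point there by
Theorem~\ref{thm:main}.
\end{proof}

\end{document}
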